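\documentclass[10pt]{amsart}
\usepackage{a4}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{quest}{Question}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Comp}{\mathbb{C}}
\newcommand{\Gb}{\mathbb{G}}
\newcommand{\Gh}{\widehat{\mathbb{G}}}
\newcommand{\Mh}{\widehat{M}}
\newcommand{\Dh}{\widehat{\Delta}}
\newcommand{\nh}{\widehat{\nabla}}
\newcommand{\ot}{\otimes}
\newcommand{\vt}{\mathbin{\bar{\otimes}}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}
\title[Operator biflatness of $L^1$-algebras]{Operator biflatness of the $L^1$-algebras of locally compact quantum groups}
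\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{operator biflatness, operator amenability, locally compact quantum group, co-amenability, Drinfeld double, Fourier algebra}
\thanks{2020 {\it Mathematics Subject Classification}. Primary 46L67, Secondary 43A07, 43A30, 46L07}

\begin{abstract}
We prove that the $L^1$-algebra of an arbitrary locally compact quantum group $\Gb$ is operator biflat if and only if $\Gb$ has an invariant mean which is also invariant under the adjoint action of $\Gh$. For compact $\Gb$ this is the theorem of Caspers, Lee and Ricard. We also prove that $\Gb$ is amenable if and only if $\Gh$ is co-amenable. It follows that $L^1(\Gb)$ is operator amenable exactly when the Drinfeld double of $\Gb$ is amenable, and that a Fourier algebra $A(G)$ is operator biflat exactly when $G$ is a quasi-[SIN] group. In general the Kac property is not necessary for operator amenability, and it is not sufficient even when $\Gb$ is amenable and co-amenable.
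\end{abstract}

\maketitle

\section{Introduction}

Amenability of a locally compact group $G$ can be read off from either of two algebras. It is equivalent to amenability of $L^1(G)$ by a theorem of B.E. Johnson \cite{J}, and to operator amenability of the Fourier algebra $A(G)$ by a theorem of Z.-J. Ruan \cite{Ruan95}. Both algebras are of the form $L^1(\Gb)$ for a locally compact quantum group $\Gb$, and Ruan obtained a similar result for compact Kac algebras \cite{Ruan96}. V. Runde conjectured that in general $L^1(\Gb)$ is operator amenable if and only if $\Gb$ is amenable and co-amenable (see \cite[Conjecture 1]{CLR}).

M. Caspers, H.H. Lee and \'E. Ricard refuted this conjecture by means of operator biflatness. A completely contractive Banach algebra is {\it operator biflat} if the adjoint of its multiplication has a completely bounded bimodule left inverse, called a {\it splitting homomorphism}. Operator amenability amounts to operator biflatness together with a bounded approximate identity \cite[Theorem 2.4]{RX}. The main theorem of \cite{CLR} says that a compact quantum group with operator biflat $L^1$-algebra is of Kac type. Its proof depends on the Peter--Weyl theory, and it leaves the following question.

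\begin{quest}\label{q1}
For which locally compact quantum groups $\Gb$ is $L^1(\Gb)$ operator biflat, or operator amenable? Is the Kac property what Runde's conjecture was missing?
\end{quest}

Later work has mostly concerned completely contractive splitting homomorphisms, which are conditional expectations. J. Crann \cite[Section 5]{Cr} proved a self-duality theorem for a stronger form of biflatness with constant one, and found an obstruction for non-Kac discrete quantum groups. The question has remained open even for Fourier algebras. It is known that $A(G)$ is operator biflat when $G$ is {\it quasi-}[SIN], that is, when $L^1(G)$ has a bounded approximate identity $(f_i)$ with $\delta_s*f_i-f_i*\delta_s\to0$ for all $s\in G$ \cite{RX,ARS}. Crann and Z. Tanko \cite{CT} showed that biflatness fails for non-amenable almost connected groups. They conjectured that a completely contractive splitting homomorphism exists only for quasi-[SIN] groups.

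Operator amenability is also tied to an older problem, which goes back to D. Voiculescu \cite{Voi}.

\begin{quest}\label{q2}
If $\Gb$ is amenable, must $\Gh$ be co-amenable?
\end{quest}

The answer is known to be positive for groups and their duals, for discrete quantum groups \cite{Ruan96,Tom06}, and under an approximation property \cite[Section 7]{Cr}. The general case is recorded as open in \cite{CDK}.

We answer both questions, with no compactness, regularity or separability assumption. Let $W\in L^\infty(\Gb)\vt L^\infty(\Gh)$ be the left fundamental unitary. Our main theorem is the following.

\begin{thm}\label{thm-main}
For a locally compact quantum group $\Gb$ the following are equivalent.
\begin{enumerate}
\item $L^1(\Gb)$ is operator biflat.
\item $L^1(\Gb)$ has a unital completely positive splitting homomorphism.
\item There is a left invariant mean $m$ on $L^\infty(\Gb)$ such that
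\begin{equation}\label{eq-inner}
(m\ot id)\big(W(x\ot1)W^*\big)=m(x)1,\qquad x\in L^\infty(\Gb).
\end{equation}
\end{enumerate}
\end{thm}

Means of this kind were introduced in connection with condition (2) in \cite[Section 4]{CT} and \cite[Section 5]{Cr}. What is new is that an arbitrary completely bounded splitting homomorphism produces one. If $\Gb$ is compact, then $m$ is the Haar state and \eqref{eq-inner} is the Kac property, so the theorem of \cite{CLR} is a special case (Corollary \ref{cor-compact}).

\begin{thm}\label{thm-dual}
A locally compact quantum group $\Gb$ is amenable if and only if $\Gh$ is co-amenable.
\end{thm}

Together the two theorems give the corrected form of Runde's conjecture.

\begin{thm}\label{thm-amen}
For a locally compact quantum group $\Gb$ the following are equivalent.
\begin{enumerate}
\item $L^1(\Gb)$ is operator amenable.
\item $L^1(\Gh)$ is operator amenable.
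\item There is a state $n$ on $B(L^2(\Gb))$ such that, for all $T\in B(L^2(\Gb))$,
$$(id\ot n)\big(W^*(1\ot T)W\big)=n(T)1=(n\ot id)\big(W(T\ot1)W^*\big).$$
\item The Drinfeld double $D(\Gb)$ is amenable.
\end{enumerate}
\end{thm}

For discrete $\Gb$, condition (4) was analysed by Daws, Krajczok and Voigt \cite[Section 7]{DKV}. We also obtain the conjecture of Crann and Tanko, without the restriction on the norm.

\begin{cor}\label{cor-fourier}
Let $G$ be a locally compact group. Then $A(G)$ is operator biflat if and only if $G$ is quasi-{\rm[SIN]}.
\end{cor}

The second part of Question \ref{q1} has a negative answer in both directions. In particular, Runde's conjecture fails already for Kac algebras.

\begin{cor}\label{cor-examples}
There is an amenable and co-amenable Kac algebra whose $L^1$-algebra is not operator biflat. There is also a locally compact quantum group with non-trivial scaling group whose $L^1$-algebra is operator amenable.
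\end{cor}

Section \ref{sec-prelim} fixes notation. Theorem \ref{thm-main} is proved in section \ref{sec-main} and Theorem \ref{thm-dual} in section \ref{sec-dual}; these two sections are independent. The remaining statements are derived in section \ref{sec-cons}. Basic operator space theory and the standard form of a von Neumann algebra \cite{Haa} are used freely.

\section{Preliminaries}\label{sec-prelim}

\subsection{Locally compact quantum groups}

We follow \cite{KV}. Write $\Gb=(M,\Delta)$, $\Gh=(\Mh,\Dh)$ and $L^1(\Gb)=M_*$, with product $\omega*\psi=(\omega\ot\psi)\Delta$. Both $M$ and $\Mh$ act standardly on $H=L^2(\Gb)$. The modular operators of the two left Haar weights are $\nabla$ and $\nh$, and the modular conjugation of the second is $\widehat J$. We put $\omega_{\xi,\eta}(T)=\la T\xi,\eta\ra$ and $\omega_\eta=\omega_{\eta,\eta}$.

There are unitaries $W\in M\vt\Mh$, $V\in\Mh'\vt M$ and $\widehat V\in M'\vt\Mh$ such that, for $x\in M$ and $y\in\Mh$,
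\begin{gather*}
\Delta(x)=W^*(1\ot x)W=V(x\ot1)V^*,\\
\Dh^{\rm op}(y)=W(y\ot1)W^*,\qquad \Dh(y)=\widehat V(y\ot1)\widehat V^*,\\
(\Delta\ot id)(W)=W_{13}W_{23},\qquad (id\ot\Dh)(W)=W_{13}W_{12}.
\end{gather*}
The pentagon equation will be used in the form
\begin{equation}\label{eq-pent}
W_{23}W_{12}^*=W_{13}^*W_{12}^*W_{23}.
\end{equation}
The slices $(id\ot\omega)(\widehat V)$ generate $M'$. The slices $(\omega\ot id)(W^*)$ are norm dense in $C_0(\Gh)$, and $W$ is a multiplier of $K(H)\ot_{\min}C_0(\Gh)$. Moreover, $W$ commutes with $\nh^{it}\ot\nabla^{it}$, and the left fundamental unitary of $\Gh$ is the flip of $W^*$. Finally, $\Delta(x)=x\ot1$ only for scalar $x$.

For $T\in B(H)$ and normal states $\omega$ on $M$ and $\nu$ on $\Mh$ we set
\begin{align*}
\gamma(T)&=W^*(1\ot T)W, & \gamma_\omega&=(\omega\ot id)\gamma,\\
\beta(T)&=W(T\ot1)W^*, & \beta_\nu&=(id\ot\nu)\beta.
\end{align*}
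The maps $\gamma_\omega$ and $\beta_\nu$ preserve both $M$ and $\Mh$. A functional $m$ is {\it $\gamma$-invariant} if $m\circ\gamma_\omega=m$ for all $\omega$, and $\beta$-invariance is defined in the same way. Left invariant means on $M$ are the $\gamma$-invariant states on $M$, and left invariant means on $\Mh$ are the $\beta$-invariant states on $\Mh$. Condition \eqref{eq-inner} is $\beta$-invariance on $M$.

We call $\Gb$ {\it amenable} if $M$ has a left invariant mean, and {\it co-amenable} if $L^1(\Gb)$ has a bounded approximate identity. By \cite[Theorems 3.1 and 3.2]{BT}, $\Gb$ is co-amenable if and only if $C_0(\Gb)$ has a character, and co-amenability of $\Gh$ implies amenability of $\Gb$.

We also use Day's convexity argument. If a state on $M$ is invariant under a family of normal unital positive maps $T$, then there is a net of normal states $\psi_i$ with $\norm{\psi_i\circ T-\psi_i}\to0$ for each $T$ in the family.

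\subsection{Splitting homomorphisms}

Let $\Theta:\A\to\B$ be a completely bounded map between von Neumann algebras, not necessarily normal. Its amplification $\Theta\ot id:\A\vt B(K)\to\B\vt B(K)$ is determined by
$$(id\ot\omega)(\Theta\ot id)=\Theta(id\ot\omega),\qquad\omega\in B(K)_*.$$
It is a $B(K)$-bimodule map, it commutes with normal completely bounded maps applied to the second leg, and it is completely positive if $\Theta$ is. In this notation, a splitting homomorphism for $L^1(\Gb)$ is a completely bounded map $\theta:M\vt M\to M$ with
\begin{equation}\label{eq-split}
\theta\Delta=id,\qquad \Delta\theta=(id\ot\theta)(\Delta\ot id)=(\theta\ot id)(id\ot\Delta).
\end{equation}

\section{Proof of the main result}\label{sec-main}

A completely bounded splitting homomorphism need not be a $\Delta(M)$-bimodule map, so it does not directly give \eqref{eq-inner}. We remedy this with an abstract averaging lemma. Averaging along rows comes from E. Christensen and A. Sinclair \cite{CS}. The use of the parallelogram law at an almost minimal factorization is adapted from N. Ozawa \cite{Oz}.

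Let $\Theta:\A\to\B$ be completely bounded and let $N\subset\A$ be a unital von Neumann subalgebra. A {\it pair} $p=(u,v)$ on a Hilbert space $K$ consists of unitaries $u\in\A\vt B(K)$ and $v\in\B\vt B(K)$. Pairs have direct sums, and tensor products $(u,v)\ot(u',v')=(u_{12}u'_{13},v_{12}v'_{13})$. We write $1_K$ for the pair $(1,1)$ on $K$. Put
$$\Phi_p(X)=v\,(\Theta\ot id)(u^*Xu)\,v^*,\qquad X\in\A\vt B(K).$$
We call $p$ {\it admissible} for $\Theta$ if $\Phi_p$ maps $N\vt B(K)$ into $1\ot B(K)$ and $\Phi_p(1\ot T)=1\ot T$ for all $T\in B(K)$.

\begin{lem}\label{lem-average}
Let $\Sc$ be a family of admissible pairs which is closed under $\oplus$ and $\ot$, contains $1_\Comp$, and contains $1_K$ whenever it contains a pair on $K$. Then there is $m\in N^*$ with $m(1)=1$ such that
$$(m\ot id)\big(u(x\ot1)u^*\big)=m(x)1$$
whenever $(u,v)\in\Sc$, $x\in N$ and $u(x\ot1)u^*\in N\vt B(K)$.
\end{lem}

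\begin{proof}
Let $\B\subset B(L)$. Write $\Theta=A^*\pi(\cdot)B$ with a unital $*$-representation $\pi:\A\to B(L')$ and $A,B\in B(L,L')$. For $C\in B(L,L')$, a pair $p=(u,v)\in\Sc$ on $K$ and a unit vector $\eta\in K$, set
$$C_{p,\eta}=(id\ot\omega_\eta)\big((\pi\ot id)(u)(C\ot1)v^*\big)=\sum_j\pi(u_j)\,C\,v_j^*.$$
Here $u_j=(id\ot\omega_{e_j,\eta})(u)$ for an orthonormal basis $(e_j)$ of $K$, and $v_j$ is defined likewise. The sum converges strongly, since $(\pi(u_j))_j$ and $(v_j)_j$ are contractive rows. We have $\norm{C_{p,\eta}}\le\norm C$ and
\begin{equation}\label{eq-semigroup}
(C_{q,\eta'})_{p,\eta}=C_{p\ot q,\,\eta\ot\eta'},\qquad
\tfrac12(C+C_{p,\eta})=C_{1_\Comp\oplus p,\,(1\oplus\eta)/\sqrt2}.
\end{equation}
These identities do not require $\pi$ to be normal. Let $a=\inf\norm{A_{p,\eta}}$ and $b=\inf\norm{B_{p,\eta}}$, the infima being over all $p$ and $\eta$. Fix $\varepsilon>0$ and choose $A'=A_{q_1,\eta_1}$ and $B'=B_{q_2,\eta_2}$ with
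$$\norm{A'}^2\le a^2+\varepsilon^2,\qquad\norm{B'}^2\le b^2+\varepsilon^2.$$
Put $\Theta'=A'^*\pi(\cdot)B'$.

We first check that every $p\in\Sc$ is admissible for $\Theta'$. Let $q=q_1\oplus q_2$ and let $e$ be the rank one operator $\la\cdot,\eta_2\ra\eta_1$ on the space of $q$. Expanding the sums gives
$$\Theta'(Y)=(id\ot\omega_{\eta_2,\eta_1})\Phi_q(Y\ot e),\qquad Y\in\A.$$
Hence $\Theta'$ takes values in $\B$, and the maps $\Phi'_p$ associated with $\Theta'$ satisfy
$$\Phi'_p(X)=(id\ot id\ot\omega_{\eta_2,\eta_1})\Phi_{p\ot q}(X\ot e).$$
Since $p\ot q$ is admissible for $\Theta$ and $\omega_{\eta_2,\eta_1}(e)=1$, the claim follows. Taking $p=1_\Comp$, we see that $\Theta'(x)=m_\varepsilon(x)1$ for $x\in N$, where $m_\varepsilon(1)=1$ and $\norm{m_\varepsilon}\le\norm A\norm B$.

Now fix $p=(u,v)\in\Sc$ on $K$, a unit vector $\eta\in K$ and $X\in N\vt B(K)$. Consider
$$F_0=(\Theta'\ot id)(X),\quad F_1=v(\Theta'\ot id)(u^*X),\quad F_2=v(\Theta'\ot id)(u^*Xu)v^*.$$
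These are matrix entries of the image of $\left(\begin{smallmatrix}X&X\\X&X\end{smallmatrix}\right)$ under $\Phi'_{p\oplus1_K}$. Therefore $F_k=1\ot f_k$ with $f_k\in B(K)$.

By \eqref{eq-semigroup} we have $\norm{B'+B'_{p,\eta}}\ge2b$. Choose a unit vector $\zeta\in L$ with $\|B'\zeta+B'_{p,\eta}\zeta\|^2\ge4(b^2-\varepsilon^2)$. Let $\pi\ot id=\iota^*\Pi(\cdot)\iota$ be a Stinespring dilation, with $\iota$ an isometry, and put
$$\xi_1=\iota(B'\zeta\ot\eta),\qquad\xi_2=\Pi(u)\,\iota\,(B'\ot1)v^*(\zeta\ot\eta).$$
Both vectors have norm at most $\norm{B'}$, and $\norm{\xi_1+\xi_2}\ge\|B'\zeta+B'_{p,\eta}\zeta\|$. The parallelogram law gives $\norm{\xi_1-\xi_2}^2\le8\varepsilon^2$. Since
$$(F_2-F_1)(\zeta\ot\eta)=v(A'^*\ot1)\,\iota^*\Pi(u^*X)(\xi_2-\xi_1),$$
we obtain $\norm{(f_2-f_1)\eta}\le3\varepsilon\norm A\norm X$.

The same argument with $A'$ in place of $B'$ gives a unit vector $\zeta'$ and vectors $\xi_1',\xi_2'$ with $\norm{\xi_1'-\xi_2'}^2\le8\varepsilon^2$ and
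$$(F_1-F_0)^*(\zeta'\ot\eta)=(B'^*\ot1)\,\iota^*\Pi(X^*)(\xi'_2-\xi'_1).$$
Thus $\norm{(f_1-f_0)^*\eta}\le3\varepsilon\norm B\norm X$. The vectors $\zeta$ and $\zeta'$ may differ, but they do not appear in these two estimates. Adding the estimates,
$$|\omega_\eta(f_2-f_0)|\le3\varepsilon(\norm A+\norm B)\norm X.$$
For $X=u(x\ot1)u^*$ we have $f_2=m_\varepsilon(x)1$ and $f_0=(m_\varepsilon\ot id)(X)$. Hence any weak$^*$ cluster point of $m_\varepsilon$ as $\varepsilon\to0$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The implication (2)$\Rightarrow$(1) is trivial.

(1)$\Rightarrow$(3). Let $\theta$ satisfy \eqref{eq-split}. To obtain both invariance properties at once, we add two outer legs:
$$\Theta=id\ot\theta\ot id:\ \A=B(H)\vt M\vt M\vt B(H)\ \to\ \B=B(H)\vt M\vt B(H).$$
Label the legs of $\A$ by $1,2,3,4$ and those of $\B$ by $1,0,4$. Auxiliary legs are labelled by letters. With $\Delta^{(2)}=(\Delta\ot id)\Delta$, the identities \eqref{eq-split} give
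\begin{equation}\label{eq-Theta}
\Theta\circ(\Delta\ot\Delta)=\Delta^{(2)}\circ\theta.
\end{equation}
Let $j(x)=\Delta(x)_{12}$ and $N=j(M)\subset\A$. For a unitary corepresentation $U\in M\vt B(K)$, so that $(\Delta\ot id)(U)=U_{13}U_{23}$, put
$$Z^U=U_{1a}U_{2a}U_{3a}U_{4a},\qquad\widetilde Z^U=U_{1a}U_{0a}U_{4a}.$$
Consider the two pairs on $H$ given by $z=(Z^W,\widetilde Z^W)$ and $r=(R,R)$, where $R=W_{b1}^*V_{4b}^*$. They implement $\beta$ and $\gamma$:
\begin{equation}\label{eq-implement}
Z^W(j(x)\ot1)Z^{W*}=(j\ot id)\beta(x),\qquad
R(j(x)\ot1)R^*=(j\ot id)\Delta^{\rm op}(x).
\end{equation}
Let $\Sc$ be the family generated by $1_\Comp$, $1_H$, $z$ and $r$ under $\oplus$ and $\ot$. We claim that every member of $\Sc$ has the form
\begin{equation}\label{eq-normal}
p=(Z^UY,\widetilde Z^UY),
\end{equation}
where $U$ is a unitary corepresentation on $K$ and $Y$ is a unitary acting only on the legs $1$, $4$ and on $K$.

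The two formulas for $\Delta$, combined with $(\Delta\ot id)(W)=W_{13}W_{23}$, give
$$W_{1a}W_{b1}^*=W_{ba}^*W_{b1}^*W_{1a},\qquad W_{4a}V_{4b}^*=V_{4b}^*W_{4a}W_{ba}.$$
Indicating auxiliary legs by subscripts, we deduce
$$R_bZ^W_a=W_{ba}\,Z^W_aR_b\,W_{ba}^*,$$
and the same identity holds for $\widetilde Z^W$. In a tensor product of the generators, each factor has its own auxiliary leg, so $W_{ba}$ commutes with all the other factors. We can therefore move all copies of $R$ to the right. The cost is conjugation by a unitary on $K$, the same one for both entries of the pair. A product of copies of $Z^W$ is $Z^U$ for a tensor power $U$ of $W$. The form \eqref{eq-normal} is preserved by unitary conjugation on $K$ and by direct sums, so the claim follows.

Next we show that every pair of the form \eqref{eq-normal} is admissible. The map $\Theta\ot id$ is a bimodule map over the operators on the legs $1$, $4$ and $K$, so $Y$ cancels in $\Phi_p$. Let $X=(j\ot id)(X^0)$ with $X^0\in M\vt B(K)$. In the standard numbering of the legs of $M\vt M\vt B(K)$, we have $Z^U=(\Delta\ot\Delta\ot id)(U_{13}U_{23})$. So \eqref{eq-Theta} gives
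$$\Phi_p(X)=(\Delta^{(2)}\ot id)(UFU^*),\qquad F=(\theta\ot id)\big(U_{23}^*U_{13}^*X^0_{13}U_{13}U_{23}\big).$$
From $\Delta\theta=(\theta\ot id)(id\ot\Delta)$ we get $(\Delta\ot id)(F)=U_{23}^*F_{13}U_{23}$. Hence $(\Delta\ot id)(UFU^*)=(UFU^*)_{13}$, which forces $UFU^*\in1\ot B(K)$. If $X^0=1\ot T$, then $\theta\Delta=id$ gives $F=U^*(1\ot T)U$, and so $\Phi_p(1\ot T)=1\ot T$.

By Lemma \ref{lem-average} and \eqref{eq-implement}, there is a functional $m\in M^*$ with $m(1)=1$ which is invariant under both $\beta$ and $\gamma$. We may replace $m$ by its hermitian part. Let $m=m_+-m_-$ be the Jordan decomposition, and let $T$ be one of the unital positive maps $\gamma_\omega$, $\beta_\nu$. Then $m=m_+T-m_-T$ and $\norm{m_+T}+\norm{m_-T}=\norm m$. By uniqueness of the Jordan decomposition, $m_+T=m_+$. Since $m_+(1)\ge1$, the state $m_+/m_+(1)$ satisfies (3).

(3)$\Rightarrow$(2). This direction is essentially in \cite[Section 5]{Cr}; we verify it in our conventions. Define a unital completely positive map $\theta:M\vt M\to B(H)$ by
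$$\theta(X)=(m\ot id)(Y),\qquad Y=WXW^*.$$
Clearly $\theta\Delta=id$. Since $\widehat V_{23}$ commutes with $X_{12}$, we have $\widehat V_{23}Y_{12}\widehat V_{23}^*=W_{13}Y_{12}W_{13}^*$. Applying $m$ to the first leg and using \eqref{eq-inner}, we see that $\theta(X)\ot1$ commutes with $\widehat V$. Thus $\theta(X)\in M$.

Since $V_{23}$ commutes with $W_{12}$,
$$(\theta\ot id)(id\ot\Delta)(X)=(m\ot id\ot id)(V_{23}Y_{12}V_{23}^*)=\Delta\theta(X).$$
Finally, by \eqref{eq-pent} and left invariance of $m$,
\begin{align*}
(id\ot\theta)(\Delta\ot id)(X)&=(id\ot m\ot id)(W_{23}W_{12}^*X_{23}W_{12}W_{23}^*)\\
&=W^*\big[(id\ot m\ot id)(\Delta\ot id)(Y)\big]W\\
&=W^*(1\ot\theta(X))W=\Delta\theta(X).\qedhere
\end{align*}
\end{proof}

\section{Amenability and co-amenability}\label{sec-dual}

For a group, one passes from almost invariant probability densities to almost invariant vectors by taking square roots and using a pointwise inequality. We also take square roots, but we replace the pointwise inequality by monotonicity under restriction to a subalgebra.

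For a normal positive functional $\rho$ on a von Neumann algebra $N$, let $\rho^{1/2}$ be its vector in the positive cone of the standard form $L^2(N)$, and let $J$ be the modular conjugation. Recall the Powers--St\o rmer inequality $\|\rho^{1/2}-\sigma^{1/2}\|^2\le\norm{\rho-\sigma}$ \cite[Lemma 2.10]{Haa}.

We need S. Vaes' unitary implementation \cite[Sections 3 and 4]{Va}. Let $\alpha:N\to M\vt N$ be a left action of $\Gb$. Let $\mu$ be a normal semifinite faithful weight on $N$, with GNS map $\Lambda_\mu:\mathfrak n_\mu\to L^2(N)$. The dual weight on the crossed product has GNS space $H\ot L^2(N)$. Denote its Tomita operator by $\widetilde T=\widetilde J\widetilde\nabla^{1/2}$, and put $\widehat T=\widehat J\nh^{1/2}$. The following facts hold.
\begin{enumerate}
\item[(a)] The unitary $U=\widetilde J(\widehat J\ot J)$ does not depend on $\mu$, and $\alpha(x)=U(1\ot x)U^*$.
\item[(b)] The vectors $\alpha(x^*)(\eta\ot\Lambda_\mu(y))$, with $x,y\in\mathfrak n_\mu$ and $\eta\in D(\widehat T)$, span a core for $\widetilde T$, and
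$$\widetilde T\,\alpha(x^*)(\eta\ot\Lambda_\mu(y))=\alpha(y^*)(\widehat T\eta\ot\Lambda_\mu(x)).$$
\item[(c)] For the action $\Delta$ on $M$ we have $U=W^*$. For any von Neumann algebra $P$, the action $\alpha\ot id$ on $N\vt P$ is implemented by $U\ot1$.
\end{enumerate}
Fact (b) is the identity $\widetilde T\widetilde\Lambda(z^*z')=\widetilde\Lambda(z'^*z)$ for $z,z'$ of the form $(a\ot1)\alpha(x)$. Such elements span a $\sigma$-strong$^*$--norm core for the GNS map $\widetilde\Lambda((a\ot1)\alpha(x))=\widehat\Lambda(a)\ot\Lambda_\mu(x)$ \cite[Definition 3.4]{Va}. The first part of (c) is \cite[Propositions 2.4 and 4.3]{Va} for the right Haar weight. The second part holds because the dual weight of $\mu\ot\mu'$ is $\widetilde\mu\ot\mu'$.

For $\eta\in D(\nh^{1/2})$ define
$$K^\alpha_\eta=(\omega_{\nh^{1/2}\eta,\,\eta}\ot id)(U)\in B(L^2(N)).$$
The next lemma is an equivariant relative of the Lieb--Uhlmann monotonicity theorem \cite{Uh}. Its proof follows the modular operator method of D. Petz \cite{Pe}.

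\begin{lem}\label{lem-mono}
Let $N_0\subset N$ be a unital von Neumann subalgebra with $\alpha(N_0)\subset M\vt N_0$, and let $\alpha_0$ be the restricted action. Let $\rho,\sigma\in N_*^+$ have restrictions $\rho_0,\sigma_0$ to $N_0$. Then
$$0\le\la K^\alpha_\eta\rho^{1/2},\sigma^{1/2}\ra\le\la K^{\alpha_0}_\eta\rho_0^{1/2},\sigma_0^{1/2}\ra.$$
\end{lem}

\begin{proof}
Let $e$ be the support of $\rho$ and let $\zeta=\rho^{1/2}$. Take $\mu=\rho+\rho^\perp$, where $\rho^\perp$ is a normal semifinite weight with support $1-e$. Then $xe\in\mathfrak n_\mu$ and $\Lambda_\mu(xe)=x\zeta$ for every $x\in N$.

For $z\in N$ put $\xi_z=\alpha(e)(\eta\ot z\zeta)$. By (b), $\widetilde T\xi_z=\alpha(ez^*)(\widehat T\eta\ot\zeta)$. By (a), $\widetilde J=(\widehat J\ot J)U^*$, so $\widetilde J\alpha(x)=(1\ot JxJ)\widetilde J$. Hence
$$\widetilde\nabla^{1/2}\xi_z=(1\ot Jez^*J)\,U(\nh^{1/2}\eta\ot\zeta).$$
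Now $\alpha(e)$ commutes with $1\ot JNJ$, we have $\alpha(e)U=U(1\ot e)$, and $e\zeta=JeJ\zeta=\zeta$. Taking the inner product with $\xi_z$ therefore gives
\begin{equation}\label{eq-quarter}
\|\widetilde\nabla^{1/4}\xi_z\|^2=\la K^\alpha_\eta\zeta,\,zJzJ\zeta\ra.
\end{equation}

Make the same construction for $(N_0,\rho_0)$, marking its objects with the index $0$. Note that $e\le e_0$. Since $\rho_0\le\mu_0$, there is a contraction $s:L^2(N_0)\to L^2(N)$ with $s\Lambda_{\mu_0}(y)=y\zeta$, and $s$ intertwines the left actions of $N_0$. The contraction $C=\alpha(e)(1\ot s)$ satisfies
$$C\,\alpha_0(x^*)(\eta'\ot\Lambda_{\mu_0}(y))=\alpha((xe)^*)(\eta'\ot\Lambda_\mu(ye)),\qquad x,y\in\mathfrak n_{\mu_0},\ \eta'\in H.$$
By (b), $C\widetilde T_0\subset\widetilde TC$. Thus $\|\widetilde\nabla^{1/2}C\xi\|\le\|\widetilde\nabla_0^{1/2}\xi\|$ for $\xi\in D(\widetilde T_0)$. By the Heinz--Kato inequality \cite{Ka}, the same estimate holds with the exponent $1/4$ in place of $1/2$. For $z\in N_0$, the map $C$ sends $\alpha_0(e_0)(\eta\ot z\zeta_0)$ to $\xi_z$. So \eqref{eq-quarter} yields
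\begin{equation}\label{eq-onestate}
0\le\la K^\alpha_\eta\zeta,\,zJzJ\zeta\ra\le\la K^{\alpha_0}_\eta\zeta_0,\,zJ_0zJ_0\zeta_0\ra.
\end{equation}

Finally, apply \eqref{eq-onestate} to $N_0\ot M_2\subset N\ot M_2$ with the action $\alpha\ot id$, the functional $\rho\oplus\sigma$ and $z=1\ot e_{12}$. In this case $\zeta=\rho^{1/2}\ot e_{11}+\sigma^{1/2}\ot e_{22}$ and $zJzJ\zeta=\sigma^{1/2}\ot e_{11}$. In view of (c), this is the assertion.
\end{proof}

\begin{prop}\label{prop-reiter}
Let $(\psi_i)$ be a net of normal states on $M$ such that $\norm{\omega*\psi_i-\psi_i}\to0$ for every normal state $\omega$. Put $\zeta_i=\psi_i^{1/2}$. Then $C_0(\Gh)$ has a character, and
$$\norm{W(\eta\ot\zeta_i)-\eta\ot\zeta_i}\to0,\qquad\eta\in H.$$
\end{prop}

\begin{proof}
For $\eta\in D(\nh^{1/2})$ let $K_\eta=(\omega_{\nh^{1/2}\eta,\eta}\ot id)(W^*)\in C_0(\Gh)$. Apply Lemma \ref{lem-mono} to $N=M\vt M$, $\alpha=\Delta\ot id$ and $N_0=\Delta(M)$. The restricted action is isomorphic, through $\Delta$, to the action $\Delta$ on $M$. For normal states $\rho,\sigma$ on $M$, the lemma applied to $\rho\ot\psi_i$ and $\sigma\ot\psi_i$ gives, by (c),
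$$0\le\la K_\eta\rho^{1/2},\sigma^{1/2}\ra\le\la K_\eta(\rho*\psi_i)^{1/2},(\sigma*\psi_i)^{1/2}\ra.$$
By the Powers--St\o rmer inequality, both $(\rho*\psi_i)^{1/2}-\zeta_i$ and $(\sigma*\psi_i)^{1/2}-\zeta_i$ tend to $0$. Hence
\begin{equation}\label{eq-liminf}
\liminf_i\la K_\eta\zeta_i,\zeta_i\ra\ge\sup_{\rho,\sigma}\la K_\eta\rho^{1/2},\sigma^{1/2}\ra.
\end{equation}

The supremum equals $\norm{K_\eta}$. Indeed, $K_\eta$ preserves the positive cone, because the cone is self-dual. So $K_\eta$ commutes with $J$, and its norm can be computed on $J$-fixed vectors. Such a vector is a difference $\xi=\xi_+-\xi_-$ of orthogonal vectors in the cone. The vector $|\xi|=\xi_++\xi_-$ has the same norm as $\xi$, and $|\la K_\eta\xi,\xi'\ra|\le\la K_\eta|\xi|,|\xi'|\ra$.

Thus \eqref{eq-liminf} says that $\la K_\eta\zeta_i,\zeta_i\ra\to\norm{K_\eta}$, and consequently
$$\big\|K_\eta\zeta_i-\norm{K_\eta}\zeta_i\big\|\to0.$$
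By polarization, the operators $K_\eta$ span a dense subspace of $C_0(\Gh)$. Therefore, for every $y\in C_0(\Gh)$, the limit $\chi(y)=\lim_i\la y\zeta_i,\zeta_i\ra$ exists and $\norm{y\zeta_i-\chi(y)\zeta_i}\to0$. It follows that $\chi$ is multiplicative. It is non-zero, since $\chi(K_\eta)=\norm{K_\eta}$.

It remains to show that the unitary $u=(id\ot\chi)(W^*)$ equals $1$. We have
$$\la u\nh^{1/2}\eta,\eta\ra=\norm{K_\eta},\qquad\eta\in D(\nh^{1/2}).$$
Since $W$ commutes with $\nh^{it}\ot\nabla^{it}$, we have $K_{\nh^{it}\eta}=\nabla^{it}K_\eta\nabla^{-it}$. So the right hand side above is unchanged when $\eta$ is replaced by $\nh^{it}\eta$. By polarization, $u$ commutes with $\nh^{it}$. The displayed formula now reads $\la u\nh^{1/4}\eta,\nh^{1/4}\eta\ra\ge0$. Hence $u$ is a positive unitary, and $u=1$. This means that $\la W^*(\eta\ot\zeta_i),\eta\ot\zeta_i\ra\to\norm\eta^2$ for all $\eta\in H$, which completes the proof.
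\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-dual}]
If $\Gb$ is amenable, Day's argument provides a net as in Proposition \ref{prop-reiter}. So $C_0(\Gh)$ has a character and $\Gh$ is co-amenable. The converse is \cite[Theorem 3.2]{BT}.
\end{proof}

\section{Consequences and examples}\label{sec-cons}

\subsection{Operator amenability}

The Drinfeld double $D(\Gb)$ \cite{BV} is the locally compact quantum group with underlying algebra $M\vt\Mh$ and co-multiplication
$$\Delta_D=(id\ot\varsigma\ot id)(id\ot\Ad W\ot id)(\Delta\ot\Dh),$$
where $\varsigma$ is the flip. A {\it Yetter--Drinfeld structure} on a von Neumann algebra $N$ consists of a left action $\gamma:N\to M\vt N$ of $\Gb$ and a right action $\beta:N\to N\vt\Mh$ of $(\Mh,\Dh^{\rm op})$ such that
\begin{equation}\label{eq-YD}
(\gamma\ot id)\beta(x)=W_{13}\,(id\ot\beta)\gamma(x)\,W_{13}^*,\qquad x\in N.
\end{equation}
We use the notation $\gamma_\omega$, $\beta_\nu$ for any such structure, and call a state {\it invariant} if it is invariant under both $\gamma$ and $\beta$.

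By \eqref{eq-pent}, the maps of section \ref{sec-prelim} form a Yetter--Drinfeld structure on $B(H)$. A second example is $N=M\vt\Mh$ with
$$\gamma^D=\Delta\ot id,\qquad\beta^D(z)=W_{13}W_{23}z_{12}W_{23}^*W_{13}^*.$$
Here \eqref{eq-YD} follows from $(\Delta\ot id)(W)=W_{13}W_{23}$, and $\Delta_D$ equals $(id\ot\beta^D)\gamma^D$ up to the order of the legs.

\begin{proof}[Proof of Theorem \ref{thm-amen}]
By \cite[Theorem 2.4]{RX} and Theorems \ref{thm-main} and \ref{thm-dual}, condition (1) is equivalent to:
\begin{center}
$(*)$\quad $M$ has an invariant state $m$, and $\Mh$ has a left invariant mean $\widehat m$.
\end{center}

Assume $(*)$. We show that every Yetter--Drinfeld structure $(N,\gamma,\beta)$ has an invariant state. For any normal state $\omega_0$ on $N$, the state $n_0=\widehat m\circ(\omega_0\ot id)\beta$ is $\beta$-invariant. Let $P=(id\ot n_0)\gamma:N\to M$. Then $P\gamma_\omega=\gamma_\omega P$, because $\gamma$ is an action. Applying $n_0$ to the middle leg of \eqref{eq-YD} gives
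$$(P\ot id)\beta(x)=W(P(x)\ot1)W^*,$$
so that $P\beta_\nu=\beta_\nu P$. Hence $m\circ P$ is invariant.

For $N=B(H)$ this gives (3). For $N=M\vt\Mh$ it gives (4), since $(\omega\ot\nu\ot id)\Delta_D=\beta^D_\nu\gamma^D_\omega$ and product states span a dense subspace of $(M\vt\Mh)_*$.

Conversely, (3) implies $(*)$ by restriction to $M$ and to $\Mh$. Suppose that (4) holds, and let $n$ be a left invariant mean for $\Delta_D$. Then $n\beta^D_\nu\gamma^D_\omega=n$. By \eqref{eq-YD}, $\gamma^D_\omega\beta^D_\nu$ is the slice of $\Delta_D$ by the normal state $(\omega\ot\nu)\circ\Ad W$, so also $n\gamma^D_\omega\beta^D_\nu=n$. The families $\{\gamma^D_\omega\}$ and $\{\beta^D_\nu\}$ are closed under composition, and it follows that $n$ is invariant under each of them. Hence $x\mapsto n(x\ot1)$ is an invariant state on $M$. Moreover, \eqref{eq-YD} for $B(H)$ says that $\beta^D\circ\gamma=(\gamma\ot id)\circ\beta$ on $\Mh$. Thus $y\mapsto n(\gamma(y))$ is a $\beta$-invariant state on $\Mh$, and $(*)$ holds.

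Finally, replacing $\Gb$ by $\Gh$ interchanges the two identities in (3). Hence (2) is equivalent to (3) as well.
\end{proof}

\subsection{Compact quantum groups and Fourier algebras}

We first recover the theorem of \cite{CLR}.

\begin{cor}\label{cor-compact}
If $\Gb$ is compact and $L^1(\Gb)$ is operator biflat, then $\Gb$ is of Kac type.
\end{cor}

\begin{proof}
Let $h$ be the Haar state. Since $\gamma_h(x)=h(x)1$ on $M$, the mean in Theorem \ref{thm-main} is $h$. Let $(u_{ij})$ be an irreducible unitary corepresentation whose $Q$-matrix is ${\rm diag}(\lambda_i)$, as in \cite[Section 2]{CLR}. It is contained in $W$. So \eqref{eq-inner} and the modular property of $h$ give, for $x\in{\rm Pol}(\Gb)$,
$$h(x)=\sum_jh(u_{ij}xu_{ij}^*)=\sum_j\lambda_i\lambda_j\,h(xu_{ij}^*u_{ij}).$$
As $h$ is faithful on ${\rm Pol}(\Gb)$, we get $\sum_j\lambda_i\lambda_ju_{ij}^*u_{ij}=1$. Applying the counit gives $\lambda_i^2=1$ for all $i$.
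\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-fourier}]
Sufficiency is \cite[Theorem 2.4]{ARS}. For necessity take $M=VN(G)$. Then $H=L^2(G)$, the unitary $W$ is the function $t\mapsto\lambda_t^*$, and $\beta_\nu(x)=\int_G\lambda_t^*x\lambda_t\,\nu(t)\,dt$.

Theorem \ref{thm-main} and Day's argument give normal states $\psi_i$ which are asymptotically invariant in norm under every $\gamma_\omega$ and every $\beta_\nu$. Since $\beta_\nu\circ\Ad\lambda_s^*=\beta_{\delta_s*\nu}$, we get $\norm{\psi_i\circ\Ad\lambda_s^*-\psi_i}\to0$ for each $s\in G$. Put $\zeta_i=\psi_i^{1/2}\in L^2(G)$ and $f_i=|\zeta_i|^2$.

The positive vector of $\psi_i\circ\Ad\lambda_s^*$ is $\lambda_sJ\lambda_sJ\zeta_i$, and its squared modulus is $\delta_s*f_i*\delta_{s^{-1}}$. So the Powers--St\o rmer inequality gives $\norm{\delta_s*f_i*\delta_{s^{-1}}-f_i}_1\to0$. By Proposition \ref{prop-reiter},
$$\int_G\norm{\lambda_t^*\eta-\eta}^2f_i(t)\,dt\to0,\qquad\eta\in L^2(G).$$
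Given a neighbourhood $O$ of the identity, choose a unit vector $\eta$ with support so small that $\lambda_t^*\eta\perp\eta$ for $t\notin O$. Then $\int_{G\setminus O}f_i\to0$. Hence $(f_i)$ is a bounded approximate identity, and $G$ is quasi-[SIN].
\end{proof}

\subsection{Bicrossed products}

Let $G$ be a second countable locally compact group. Let $G_1,G_2$ be closed subgroups with $G_1\cap G_2=\{e\}$ and $G_1G_2$ conull. For almost every $x\in G$ write $x=p_1(x)p_2(x)$ with $p_k(x)\in G_k$, and define $q(x)\in G_1$ by $x\in G_2\,q(x)$.

The bicrossed product $\Gb$ is described in \cite[Section 3]{BSV}; we use the quantum group denoted there by $(\hat M,\hat\delta)$. The product map identifies $H=L^2(G_2\times G_1)$ with $L^2(G)$, for a measure equivalent to Haar measure. The algebra $M=L^\infty(G_2)\rtimes G_1$ is generated by the functions of $p_2$ and the right translations by $G_1$. Up to a Radon--Nikodym factor,
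$$(W\xi)(x,y)=\xi(x',y'),\qquad y'=p_2(x)^{-1}y,\quad x'=x\,p_1(y').$$
By \cite[Proposition 3.6]{BSV},
$$C_0(\Gb)=C_0(G_1\backslash G)\rtimes_rG_1,\qquad C_0(\Gh)=G_2\ltimes_rC_0(G/G_2).$$
The trivial cosets are fixed points of these two actions. So $C_0(\Gb)$ has a character if $G_1$ is amenable, and $C_0(\Gh)$ has one if $G_2$ is amenable.

\begin{prop}\label{prop-bicrossed}
Suppose that $G_1$ is abelian. Then $L^1(\Gb)$ is operator biflat if and only if it is operator amenable, if and only if $G$ is amenable.
\end{prop}

\begin{proof}
Since $\Gb$ is co-amenable, the first two conditions agree. Put $\kappa(x)=p_2(x)G_1$. The map $f\mapsto f\circ\kappa$ identifies $L^\infty(G/G_1)$ with the copy of $L^\infty(G_2)$ in $M$. We have
$$x'=p_1(x)\,p_2(x)p_1(y')=p_1(x)p_1(y)\cdot p_2(y)p_2(y')^{-1}.$$
It follows that $\kappa(x')=p_1(y)^{-1}\kappa(x)$ and $\kappa(y)=p_2(x')\kappa(y')$. Therefore
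$$\beta(f\circ\kappa)(x,y)=f\big(p_1(y)^{-1}\kappa(x)\big),\qquad
\gamma(f\circ\kappa)(x,y)=f\big(p_2(x)\kappa(y)\big).$$
So, on $L^\infty(G/G_1)$, the maps $\beta_\nu$ and $\gamma_\omega$ are exactly the averages of translations against absolutely continuous probability measures on $G_1$ and on $G_2$, respectively.

Suppose that $L^1(\Gb)$ is operator biflat. The mean of Theorem \ref{thm-main} restricts to a mean on $L^\infty(G/G_1)$ which is invariant under these averages, and hence under $G_1$ and $G_2$. These subgroups generate $G$, because $G_1G_2$ is conull. Thus $G/G_1$ has a $G$-invariant mean. Since $G_1$ is amenable, so is $G$ \cite{Ey}.

Conversely, suppose that $G$ is amenable. A topologically left invariant mean on $G$ restricts to a mean $n$ on $L^\infty(G/G_1)$ which is invariant under all the above averages. For $\chi\in\widehat{G_1}$ let $e_\chi$ be multiplication by $\chi\circ q$. Then $\Ad e_\chi$ is the dual action on $M$, whose fixed point algebra is $L^\infty(G/G_1)$. From $q(y')=q(y)$ and $q(x')=q(x)p_1(y')$ we get
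$$(1\ot e_\chi)W=W(1\ot e_\chi),\qquad(e_\chi\ot1)W=W\big(e_\chi\ot(\overline\chi\circ p_1)\big).$$
Hence $\Ad e_\chi$ commutes with all $\gamma_\omega$ and $\beta_\nu$. Averaging $\Ad e_\chi$ with an invariant mean on the abelian group $\widehat{G_1}$ gives a conditional expectation $E:M\to L^\infty(G/G_1)$. It commutes with $\gamma_\omega$ and $\beta_\nu$, because these maps are normal. So $n\circ E$ satisfies condition (3) of Theorem \ref{thm-main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-examples}]
Take the discrete group $G=GL_2(\mathbb Q)$ and its subgroups
$$G_1=\left\{\begin{pmatrix}a&-b\\b&a\end{pmatrix}:(a,b)\ne(0,0)\right\},\qquad
G_2=\left\{\begin{pmatrix}1&c\\0&d\end{pmatrix}:d\ne0\right\}.$$
The abelian group $G_1$ acts simply transitively on $\mathbb Q^2\setminus\{0\}$, and the solvable group $G_2$ is the stabilizer of the first basis vector. Hence $G=G_1G_2$ and $G_1\cap G_2=\{e\}$. All three groups are discrete, so $\Gb$ is a Kac algebra \cite[Corollary 2.17]{VV}. Both $\Gb$ and $\Gh$ are co-amenable, so $\Gb$ is also amenable. But $G$ contains a non-abelian free group, so $L^1(\Gb)$ is not operator biflat by Proposition \ref{prop-bicrossed}.

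For the second statement take the group $G=\mathbb R\rtimes\mathbb R^\times$ of affine transformations of the line. Let $G_1$ and $G_2$ be the stabilizers of two distinct points. The bicrossed product $\Gb$ is the quantum $ax+b$ group of Baaj and Skandalis, whose scaling group is non-trivial \cite[Section 5]{VV}. Since $G_1$ is abelian and $G$ is amenable, $L^1(\Gb)$ is operator amenable by Proposition \ref{prop-bicrossed}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ARS} O. Yu. Aristov, V. Runde and N. Spronk, {\it Operator biflatness of the Fourier algebra and approximate indicators for subgroups}, J. Funct. Anal. 209 (2004), 367--387.

\bibitem{BSV} S. Baaj, G. Skandalis and S. Vaes, {\it Non-semi-regular quantum groups coming from number theory}, Comm. Math. Phys. 235 (2003), 139--167.

\bibitem{BV} S. Baaj and S. Vaes, {\it Double crossed products of locally compact quantum groups}, J. Inst. Math. Jussieu 4 (2005), 135--173.

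\bibitem{BT} E. B\'edos and L. Tuset, {\it Amenability and co-amenability for locally compact quantum groups}, Internat. J. Math. 14 (2003), 865--884.

\bibitem{CLR} M. Caspers, H. H. Lee and \'E. Ricard, {\it Operator biflatness of the $L^1$-algebras of compact quantum groups}, J. Reine Angew. Math. 700 (2015), 235--244; arXiv:1301.2069.

\bibitem{CS} E. Christensen and A. M. Sinclair, {\it Module mappings into von Neumann algebras and injectivity}, Proc. London Math. Soc. 71 (1995), 618--640.

\bibitem{Cr} J. Crann, {\it Inner amenability and approximation properties of locally compact quantum groups}, Indiana Univ. Math. J. 68 (2019); arXiv:1709.01770.

\bibitem{CDK} J. Crann, J. De Ro and J. Krajczok, {\it Actions of quantum groups on dual operator spaces and their crossed products}, arXiv:2609.02822.

\bibitem{CT} J. Crann and Z. Tanko, {\it On the operator homology of the Fourier algebra and its $cb$-multiplier completion}, J. Funct. Anal. 273 (2017); arXiv:1602.05259.

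\bibitem{DKV} M. Daws, J. Krajczok and C. Voigt, {\it Averaging multipliers on locally compact quantum groups}, arXiv:2312.13626.

\bibitem{Ey} P. Eymard, {\it Moyennes invariantes et repr\'esentations unitaires}, Lecture Notes in Math. 300, Springer, 1972.

\bibitem{Haa} U. Haagerup, {\it The standard form of von Neumann algebras}, Math. Scand. 37 (1975), 271--283.

\bibitem{J} B. E. Johnson, {\it Cohomology in Banach algebras}, Mem. Amer. Math. Soc. 127 (1972).

\bibitem{Ka} T. Kato, {\it A generalization of the Heinz inequality}, Proc. Japan Acad. 37 (1961), 305--308.

\bibitem{KV} J. Kustermans and S. Vaes, {\it Locally compact quantum groups in the von Neumann algebraic setting}, Math. Scand. 92 (2003), 68--92.

\bibitem{Oz} N. Ozawa, {\it Examples of groups which are not weakly amenable}, Kyoto J. Math. 52 (2012), 333--344.

\bibitem{Pe} D. Petz, {\it Quasi-entropies for states of a von Neumann algebra}, Publ. Res. Inst. Math. Sci. 21 (1985), 787--800.

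\bibitem{Ruan95} Z.-J. Ruan, {\it The operator amenability of $A(G)$}, Amer. J. Math. 117 (1995), 1449--1474.

\bibitem{Ruan96} Z.-J. Ruan, {\it Amenability of Hopf von Neumann algebras and Kac algebras}, J. Funct. Anal. 139 (1996), 466--499.

\bibitem{RX} Z.-J. Ruan and G. Xu, {\it Splitting properties of operator bimodules and operator amenability of Kac algebras}, in: Operator theory, operator algebras and related topics (Timi\c soara, 1996), Theta Found., Bucharest, 1997, 193--216.

\bibitem{Tom06} R. Tomatsu, {\it Amenable discrete quantum groups}, J. Math. Soc. Japan 58 (2006), 949--964.

\bibitem{Uh} A. Uhlmann, {\it Relative entropy and the Wigner--Yanase--Dyson--Lieb concavity in an interpolation theory}, Comm. Math. Phys. 54 (1977), 21--32.

\bibitem{Va} S. Vaes, {\it The unitary implementation of a locally compact quantum group action}, J. Funct. Anal. 180 (2001), 426--480.

\bibitem{VV} S. Vaes and L. Vainerman, {\it Extensions of locally compact quantum groups and the bicrossed product construction}, Adv. Math. 175 (2003), 1--101.

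\bibitem{Voi} D. Voiculescu, {\it Amenability and Katz algebras}, in: Alg\`ebres d'op\'erateurs et leurs applications en physique math\'ematique, Colloq. Internat. CNRS 274, 1979, 451--457.

\end{thebibliography}

\end{document}
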